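\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\it Definition}
\newtheorem{example}[theorem]{\it Example}
\newtheorem{algorithm}[theorem]{\it Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Prob}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tv}[1]{\|#1\|_{\rm TV}}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Perfect Sampling without\\ Realizable Monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Coupling from the past requires the transitions out of all states of a
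Markov chain to be coupled at once. Fill and Machida showed that, for
monotone chains, this asks for more than the pairwise couplings that
stochastic monotonicity provides. We prove that pairwise couplings are
enough for perfect sampling. If one copy of a chain can be made to follow
another and meet it by time $\tau$, and $s$ is a known bound on the uniform
mixing time, then the stationary distribution can be sampled exactly in
$O(s+\tau)$ expected steps. The chain need not be monotone or reversible.
This gives a perfect sampler for stochastically monotone chains that uses
neither a realization nor a time reversal, and we show that in that setting
the term $s$ cannot be removed. For spin systems it gives perfect samplers
of nearly linear running time under Dobrushin's condition and from local
path couplings. In particular, proper $q$-colorings of graphs of maximum
degree $\Delta$ can be sampled perfectly in nearly linear time when
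$q>2\Delta$ and, for fixed $q$ and $\Delta$, when $q>11\Delta/6$. Coupling
from the past has reached only $q\ge(5/2+o(1))\Delta$.

\medskip\noindent
{\em Short title.\/} Perfect sampling from pairwise couplings.

\smallskip\noindent
{\em AMS\/} 2020 {\em subject classifications.\/}
Primary 60J10, 65C05; secondary 60E15, 06A06, 68W20, 05C15.
\end{abstract}

\section{Introduction}\label{s:intro}

Let $P$ be a Markov transition matrix on a finite set $S$, with a unique
stationary distribution $\pi$. By a {\em perfect sampler\/} we mean a
randomized algorithm that halts almost surely and whose output has law
exactly $\pi$. We will compare two ways of coupling the rows of $P$, and ask
which of them a perfect sampler needs.

A {\em coupling kernel\/} for a pair $(x,z)$ of states is a stochastic
kernel $k_{x,z}$ such that
\begin{equation}\label{e:kernel}
  \sum_{x'\in S}P(x,x')\,k_{x,z}(x',\cdot)=P(z,\cdot).
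\end{equation}
It tells a copy of the chain at $z$ how to move after seeing the move of a
copy at $x$. A {\em grand coupling\/} is a random map $\phi:S\to S$ such that
$\phi(x)$ has law $P(x,\cdot)$ for every $x$. Coupling proofs of rapid mixing
use the first notion. The coupling-from-the-past algorithm of Propp and
Wilson~\cite{PW} uses the second, together with a way of detecting that a
composition of the maps has become constant.

Suppose that $S$ is a poset. The matrix $P$ is {\em stochastically
monotone\/} if $P(x,U)\le P(z,U)$ for every up-set $U$ whenever $x\le z$. By
the results of Strassen~\cite{Strassen} and of Kamae, Krengel, and
O'Brien~\cite{KKO}, this is so if and only if each pair $x\le z$ has a
coupling kernel which is {\em upward\/}, meaning that $k_{x,z}(x',\cdot)$ is
carried by the states $\ge x'$. The matrix is {\em realizably monotone\/} if
it has a grand coupling by order-preserving maps. The second property is
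stronger than the first.

\begin{example}[Fill and Machida~\cite{FM}]
Let $S=\{x,y,z,w\}$ with $x<y<w$ and $x<z<w$. Let the rows of $P$ at
$x,y,z,w$ be uniform on $\{x,y\}$, $\{x,w\}$, $\{y,z\}$, $\{y,w\}$,
respectively. Then $P$ is stochastically but not realizably monotone.
\end{example}

Fill and Machida proved that such an example exists on $S$ exactly when the
cover graph of $S$ contains a cycle. Their classification has been carried
further in~\cite{FM2,Machida1}, and to continuous time
in~\cite{DLM,Machida2}. Its motivation came from perfect sampling. Monotone
coupling from the past needs a realization. Fill's
algorithm~\cite{Fill,FMMR} needs only upward kernels, but it must also
simulate the time reversal of the monotone chain. If we can do no more than
run a stochastically monotone chain forward and couple it in pairs, then
neither algorithm applies.

The gap between the two kinds of coupling is not confined to monotone
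chains.

\begin{example}\label{x:color}
Let $\pi$ be uniform on the proper $q$-colorings of a graph with $n$ vertices
and maximum degree $\Delta$. For fixed $q$ and $\Delta$, pairwise couplings
give mixing in $O(n\log n)$ steps when $q>2\Delta$ (Jerrum~\cite{Jerrum})
and, for another chain, when $q>11\Delta/6$ (Vigoda~\cite{Vigoda}). Coupling
from the past was made to work for $q$ of order $\Delta^2$ by
Huber~\cite{Huber98}, for $q>3\Delta$ by Bhandari and Chakraborty~\cite{BC},
for $q\ge(8/3+o(1))\Delta$ by Jain, Sah, and Sawhney~\cite{JSS}, and for
$q\ge(5/2+o(1))\Delta$ by Ding, Liu, Yin, and Zhou~\cite{DLYZ}. The last
paper also shows that bounding chains of the usual contractive kind cannot go
below $5\Delta/2$.
\end{example}

Our purpose is to show that a perfect sampler can do without the grand
coupling. Fix a state $x_0$, and run the chain from it to get a path
$Y_0=x_0,Y_1,\dots,Y_\tau$, which we call the {\em leader\/}. Given the
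leader and a state $Z_0$, define a {\em follower\/} by drawing $Z_{t+1}$ from
$k_{Y_t,Z_t}(Y_{t+1},\cdot)$ for $0\le t<\tau$. We assume that
\begin{equation}\label{e:meet}
  \Prob(Z_\tau=Y_\tau)\ge\tfrac12\quad\text{for every choice of $Z_0$,}
\end{equation}
and that we know an integer $s$ for which
\begin{equation}\label{e:burn}
  P^s(x,\cdot)\ge\tfrac12P^s(x_0,\cdot)\quad\text{for every $x\in S$.}
\end{equation}
Condition~\eqref{e:burn} holds at the uniform mixing time, that is, as soon
as $|P^s(x,y)-\pi(y)|\le\pi(y)/3$ for all $x$ and $y$. Our main result,
Theorem~\ref{t:main}, is that $\pi$ can then be sampled perfectly in
$O(s+\tau)$ expected steps.

Here is the idea. Followers from different states may fail on different
leaders, so there need be no leader that is met by all of them. We therefore
let each follower run by itself for $s$ steps before it starts to follow.
By~\eqref{e:burn}, its chance of meeting a {\em given\/} leader is then
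bounded below by a quantity that does not depend on where it started. We can
compute neither the chance nor the bound. But we can toss coins having these
probabilities, by sending further followers after the same leader. A
Bernoulli factory then thins the meetings until their probability is exactly
the same from every starting state. The meetings that remain are
regenerations, and the state just before a regeneration has law $\pi$.

Section~\ref{s:main} proves the main result, in a form valid on any standard
Borel space. Section~\ref{s:mono} returns to stochastically monotone chains.
On a poset of height $h$ with a least element, we obtain a perfect sampler
using $O(s+\tmix\log h)$ expected steps (Theorem~\ref{t:mono}). Apart from
$s$, this is the bound of Propp and Wilson. Theorem~\ref{t:lower} shows that
no algorithm with only pairwise access to the chain can avoid the term $s$.
Section~\ref{s:spin} treats spin systems, for which $s$ is typically
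$O(n\log n)$. We obtain nearly linear running time under Dobrushin's
condition (Theorem~\ref{t:dob}) and from local path couplings
(Theorem~\ref{t:local}). In Example~\ref{x:color} this brings perfect
sampling down to the thresholds of Jerrum and Vigoda
(Theorem~\ref{t:color}).

Several ingredients are borrowed. Running a second chain conditionally on a
stored path is a device of Fill~\cite{Fill}. The representation of $\pi$
through regenerations, and its use in sampling, come
from~\cite{AGT,MG,Wilson,HR}. Bernoulli factories are due to Keane and
O'Brien~\cite{KO}. Lee, Doucet, and {\L}atuszy\'nski~\cite{LDL}, whose method
is the closest to ours, use them to split a chain that has a known state
which is entered from everywhere with probability bounded below. Our chains
need have no such state: the stored leader takes its place.

Pairwise couplings were known to give unbiased estimators of expectations
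under $\pi$~\cite{GR,JOA}, but those estimators are signed and do not provide
samples. G\"obel, Liu, Manurangsi, and Pappik~\cite{GLMP} derive
polynomial-time perfect samplers from rapid mixing alone. They run the chain
until the error is small enough to pay for an exhaustive computation, which
for single-site dynamics takes at least order $n^2$ steps. The linear-time
samplers of~\cite{FGY,AJ} assume spatial mixing at a rate exceeding the growth
of the graph. We know of no earlier general method that turns a pairwise
coupling into a perfect sampler at constant overhead.

\section{Perfect sampling from a pairwise coupling}\label{s:main}

The goal of this section is the following theorem.

\begin{theorem}\label{t:main}
There is an algorithm with the following property. Given $x_0$, $s$, and
$\tau$ satisfying~\eqref{e:meet} and~\eqref{e:burn}, it returns a sample
distributed exactly as $\pi$. It uses the chain only by drawing from the
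distributions $P(x,\cdot)$ and $k_{x,z}(x',\cdot)$, and the expected number
of draws is at most $2000(s+\tau)$.
\end{theorem}

In Section~\ref{s:coupler} we deduce this from a more flexible statement,
Theorem~\ref{t:general}. Section~\ref{s:coins} prepares the Bernoulli
factory, and Section~\ref{s:alg} gives the algorithm and its analysis.

\subsection{Couplers and burn-in}\label{s:coupler}

Let $\pi$ be a probability measure on a standard Borel space $S$.

\begin{definition}
(a) A {\em coupler\/} for $\pi$ consists of a probability measure $\mu$ on a
standard Borel space $\Omega$, a measurable map $y:\Omega\to S$, and a
stochastic kernel $L$ from $\Omega\times S$ to $S$, such that
\[
  K(z,\cdot):=\int\mu(d\omega)\,L(\omega,z;\cdot)
\]
satisfies $\pi K=\pi$. A draw $\omega$ from $\mu$ is a {\em leader\/}, and a
draw from $L(\omega,z;\cdot)$ is a {\em follower\/} from $z$. The follower
{\em arrives\/} if it equals $y(\omega)$.

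(b) For $0<\beta\le1$, a {\em $\beta$-burn-in\/} for $\pi$ consists of a
stochastic kernel $M$ with $\pi M=\pi$ and a probability measure $\rho$ such
that $M(x,\cdot)\ge\beta\rho(\cdot)$ for every $x\in S$.
\end{definition}

We suppose that $\beta$ is known, that $y$ can be evaluated, and that
independent draws can be made from $\mu$, $L$, $M$, and $\rho$. No densities
are assumed to be available. The {\em arrival probability\/} is
\[
  p:=\int\mu(d\omega)\int\rho(dz)\,L(\omega,z;\{y(\omega)\}).
\]
It need not be known.

\begin{theorem}\label{t:general}
Given a coupler and a $\beta$-burn-in for $\pi$ with $p>0$,
Algorithm~{\rm\ref{a:main}} below is a perfect sampler for $\pi$. In
expectation it draws at most $3/(\beta p)$ leaders and at most
$459/(\beta p)$ followers. Each follower is preceded by one draw from $M$ or
$\rho$.
\end{theorem}

\begin{proof}[\bf Proof of Theorem~\ref{t:main}, given Theorem~\ref{t:general}.]
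Take $\omega=(Y_0,\dots,Y_\tau)$ and $y(\omega)=Y_\tau$. Let
$L(\omega,z;\cdot)$ be the conditional law of $Z_\tau$ given $\omega$ when
$Z_0=z$. Given $(Y_i,Z_i)_{i\le t}$, the state $Y_{t+1}$ has law
$P(Y_t,\cdot)$, so by~\eqref{e:kernel} the state $Z_{t+1}$ has law
$P(Z_t,\cdot)$. Hence $K=P^\tau$ and we have a coupler. By~\eqref{e:burn},
$M=P^s$ and $\rho=P^s(x_0,\cdot)$ form a $\frac12$-burn-in, and
$p\ge\frac12$ by~\eqref{e:meet}. The expected number of draws is at most
$12\tau+1836(s+\tau)$.
\end{proof}

\subsection{Dividing one coin by another}\label{s:coins}

By an {\em $r$-coin\/} we mean a source of independent bits, each equal to
$1$ (heads) with the unknown probability $r$. We use the following result.

\begin{proposition}[Huber~\cite{Huber16}]\label{p:huber}
For each $C>1$ and $0<\eps<1$ there is an algorithm which, given an $r$-coin
with $Cr\le1-\eps$, produces one toss of a $Cr$-coin. The expected number of
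tosses of the $r$-coin is at most $9.5\,C/\eps$.
\end{proposition}

That quotients can be simulated goes back to Nacu and Peres~\cite{NP}. We
need the cost to be $O(1/a)$ with no lower bound on the denominator $a$. The
race in the next proof is the two-coin algorithm of~\cite{GLR}.

\begin{lemma}\label{l:divide}
There is an algorithm which, given an $a$-coin and a $b$-coin with $a>0$ and
$0\le b\le a/2$, produces one toss of a $(b/a)$-coin. The expected total
number of tosses of the two coins is at most $228/a$.
\end{lemma}

\begin{proof}
In a {\em race\/}, we repeatedly pick one of the two coins uniformly at
random and toss it, until a head appears. The race is won if that head came
from the $b$-coin. This happens with probability $r=b/(a+b)\le1/3$, and a
race takes $2/(a+b)\le2/a$ tosses on average.

By Proposition~\ref{p:huber} with $C=2$ and $\eps=1/3$, we can toss a
$2r$-coin using at most $57$ races on average. Draw $G$ with
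$\Prob(G=j)=2^{-j}$ for $j\ge1$, toss the $2r$-coin $G$ times, and report
heads if all $G$ tosses are heads. The probability of heads is
\[
  \sum_{j\ge1}2^{-j}(2r)^j=\frac r{1-r}=\frac ba.
\]
By Wald's identity, the expected number of tosses is at most
$2\cdot57\cdot2/a$.
\end{proof}

\subsection{The proof of Theorem~\ref{t:general}}\label{s:alg}

For a leader $\omega$ and a state $x$, put
\begin{align*}
  a(\omega,x)&:=\int M(x,dz)\,L(\omega,z;\{y(\omega)\}),\\
  b(\omega)&:=\frac\beta2\int\rho(dz)\,L(\omega,z;\{y(\omega)\}).
\end{align*}
Since $M(x,\cdot)\ge\beta\rho$, we have
\begin{equation}\label{e:key}
  b(\omega)\le\tfrac12a(\omega,x)\quad\text{for all $\omega$ and $x$.}
\end{equation}
With $\omega$ and $x$ held fixed, both coins can be tossed as often as we
like. For the $a(\omega,x)$-coin, draw $z$ from $M(x,\cdot)$ and see whether
a follower from $z$ arrives. For the $b(\omega)$-coin, do the same with $z$
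drawn from $\rho$, and keep a head only with probability $\beta/2$. Each toss
uses one follower.

\begin{algorithm}\label{a:main}
All draws are made with fresh randomness.
\begin{enumerate}
\item[(0)] Draw a leader $\omega$, a state $z$ from $\rho$, and a follower
from $z$. Repeat all three draws until the follower arrives. Set
$X:=y(\omega)$.
\item[(1)] Draw a new leader $\omega$, a state $z$ from $M(X,\cdot)$, and a
follower $X'$ from $z$.
\item[(2)] If $X'=y(\omega)$, use Lemma~\ref{l:divide}, with this same
$\omega$, to toss a coin with heads probability $b(\omega)/a(\omega,X)$. If
it shows heads, output $X$ (not $X'$) and halt.
\item[(3)] Set $X:=X'$ and return to step~(1).
\end{enumerate}
\end{algorithm}

Almost surely the coin in step~(2) is called for only when $a(\omega,X)>0$.
By~\eqref{e:key}, Lemma~\ref{l:divide} then applies.

\begin{proof}[\bf Proof of Theorem~\ref{t:general}.]
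Define a measure $\eta$ on $S$ by
\[
  \eta(B):=\int\mu(d\omega)\,b(\omega)\,{\bf 1}\{y(\omega)\in B\}.
\]
Its total mass is $\eps:=\beta p/2\in(0,\frac12]$, and the state produced by
step~(0) has law $\eta/\eps$.

Consider one pass through steps (1)--(3), begun with $X=x$. The state $X'$
has law $Q(x,\cdot)$, where $Q:=MK$. Given $\omega$, the pass halts with
probability $b(\omega)$. Indeed, this is
$a(\omega,x)\cdot b(\omega)/a(\omega,x)$ if $a(\omega,x)>0$, and otherwise
$b(\omega)=0$ by~\eqref{e:key}. When the pass halts, $X'=y(\omega)$.
Therefore
\begin{align*}
  \Prob(\text{the pass halts},\ X'\in B)&=\eta(B),\\
  \Prob(\text{the pass does not halt},\ X'\in B)&=Q(x,B)-\eta(B)=:R(x,B).
\end{align*}
In particular the halting probability is $\eps$, whatever the value of $x$.
So the number of passes is geometric with mean $1/\eps$, and the output has
law
\[
  \sum_{j\ge0}\eps\,\frac\eta\eps R^j=\sum_{j\ge0}\eta R^j.
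\]
On the other hand, $\pi=\pi Q=\eta+\pi R$. Iteration gives
$\pi=\sum_{j<m}\eta R^j+\pi R^m$, and the last term has mass $(1-\eps)^m$.
Letting $m\to\infty$, we see that the output has law $\pi$.

It remains to count. Step~(0) uses $1/p$ leaders and $1/p$ followers on
average. A pass uses one leader. Given $x$ and $\omega$, it calls on
Lemma~\ref{l:divide} with probability $a(\omega,x)$, and the call then costs
at most $228/a(\omega,x)$ followers on average. So a pass uses at most $229$
followers on average, for every $x$. The expected number of passes is
$2/(\beta p)$, and the stated bounds follow.
\end{proof}

\begin{remark}
The leader may also be a sequence of random maps, which the follower simply
applies. In that case Theorem~\ref{t:general} requires only that {\em two\/}
trajectories be likely to meet. The composition need not become constant, and
no bounding chain is needed.
\end{remark}

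\begin{remark}
A poor choice of $\tau$ affects only the running time, provided that $p>0$.
The bound $s$, however, is needed for correctness. In this respect the
algorithm is weaker than coupling from the past, which certifies its own
output. Theorem~\ref{t:lower} shows that this cannot be helped. We also do
not claim that the algorithm is interruptible in the sense of~\cite{Fill}.
\end{remark}

\section{Stochastically monotone chains}\label{s:mono}

In this section $S$ is a finite poset with a least element $\hat0$, and $P$
is stochastically monotone. The {\em height\/} $h$ of $S$ is the largest
number of elements in a chain. Let
\[
  \bar d(t):=\max_{x,z}\tv{P^t(x,\cdot)-P^t(z,\cdot)},\qquad
  \tmix:=\min\{t\ge1:\bar d(t)\le\tfrac12\}.
\]
Recall that $\bar d$ is submultiplicative.

A {\em black box\/} for $P$ answers two kinds of calls, each with fresh
randomness. The call ${\tt step}(x)$ returns a draw from $P(x,\cdot)$. The
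call ${\tt lift}(x,z,x')$, which is legal when $x\le z$ and $P(x,x')>0$,
returns a draw from $k_{x,z}(x',\cdot)$, where $k_{x,z}$ is a fixed upward
coupling kernel. An illegal call returns an error symbol. A black box exists
exactly when $P$ is stochastically monotone. The next two theorems describe
what can be done with one.

\begin{theorem}\label{t:mono}
Given a black box for $P$, an integer $m\ge\tmix$, and an integer $s$
satisfying~\eqref{e:burn} with $x_0=\hat0$, one can sample $\pi$ perfectly
with $O(s+m\log(2h))$ expected calls.
\end{theorem}

\begin{theorem}\label{t:lower}
For each integer $\ell\ge4$ there are a poset $S$ of height $5$ with
$6\ell+3$ elements, including a least and a greatest, and a family of black
boxes on $S$ with the following properties.
\begin{enumerate}
\item[\rm(i)] Each chain in the family has $\tmix\le3$ and
satisfies~\eqref{e:burn} with $s=3\ell+4$, for every $x_0$.
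\item[\rm(ii)] Any algorithm that is a perfect sampler for every member of
the family makes at least $(\ell-3)/4$ expected calls on some member.
\end{enumerate}
\end{theorem}

\subsection{The proof of Theorem~\ref{t:mono}}

Start the leader at $\hat0$ and generate followers with {\tt lift}. Then
$Y_t\le Z_t$ for all $t$, so every call is legal. We
verify~\eqref{e:meet} by the rank argument of~\cite{PW}, which uses only two
copies of the chain. Let $g(x)\in\{1,\dots,h\}$ be the largest number of
elements in a chain with top $x$. Since $g$ is strictly increasing,
\[
  \Prob(Z_\tau\ne Y_\tau)\le\Ex\,g(Z_\tau)-\Ex\,g(Y_\tau)\le h\,\bar d(\tau).
\]
For $\tau=m\lceil\log_2(2h)\rceil$ the right side is at most $\frac12$. Now
apply Theorem~\ref{t:main}. \qed

\subsection{The proof of Theorem~\ref{t:lower}}

Let $N=3\ell$. The poset $S$ has the five levels
\[
  \{\hat0\},\quad\{u_1,\dots,u_N\},\quad\{y\},\quad\{w_1,\dots,w_N\},\quad
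  \{\hat1\},
\]
each element lying below all the elements of later levels. Let $P_0$ send
every state to $y$. For $1\le i\le N$, let $R_i$ be the transition matrix
with the following rows, all carried by the chain $u_i<y<w_i$:
\[
\begin{array}{l|ccc}
  & u_i & y & w_i\\ \hline
  \hat0 & 3/4 & 1/4 & 0\\
  u_i & 3/4 & 0 & 1/4\\
  \text{any state other than }\hat0,u_i,w_i,\hat1 & 3/8 & 1/4 & 3/8\\
  w_i & 1/4 & 0 & 3/4\\
  \hat1 & 0 & 1/4 & 3/4
\end{array}
\]
These rows increase stochastically from the first to the last. If $x<z$, then
the row of $z$ is listed no earlier than the row of $x$. So $R_i$ is
stochastically monotone, and hence so is
\[
  P_i:=(1-\delta)R_i+\delta P_0,\qquad\delta:=2^{-\ell}.
\]
If $x\le z$ and neither state is $u_i$ or $w_i$, then the rows of $P_i$ at
$x$ and $z$ give equal mass to $y$, and their restrictions to $\{u_i,w_i\}$
are stochastically ordered. For such pairs we may therefore choose the upward
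kernel so that $k_{x,z}(y,\{y\})=1$. Choose the other upward kernels
arbitrarily. Our family consists of these black boxes for $P_1,\dots,P_N$,
together with the one for $P_0$.

Property~(i) is clear for $P_0$. For $P_i$ we have $\bar d(1)\le3/4$, so
$\tmix\le3$. The stationary distribution $\pi_i$ is carried by
$\{u_i,y,w_i\}$ and satisfies $\pi_i(y)=\delta+(1-\delta)\pi_i(y)/4$. Hence
\begin{equation}\label{e:piy}
  \delta\le\pi_i(y)\le4\delta/3.
\end{equation}
By symmetry, $\pi_i(u_i)=\pi_i(w_i)\ge\delta$. For $s=3\ell+4$ we have
$\bar d(s)\le(3/4)^s\le\delta/3$. So every row of $P_i^s$ lies between
$\frac23\pi_i$ and $\frac43\pi_i$, which proves~(i).

For~(ii), consider a perfect sampler for the family, and suppose that it
makes $m<(\ell-3)/4$ expected calls on $P_0$. On $P_0$ it outputs $y$ almost
surely, and with probability at least $\frac12$ it does so within $2m$ calls.
Say that a call {\em touches\/} $i$ if $u_i$ or $w_i$ is among its arguments.
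In $2m$ calls at most $6m<N/2$ indices are touched. Averaging over $i$, we
find an index for which the event
\[
  E:=\{\text{the output is $y$, at most $2m$ calls are made, and none touches
  $i$}\}
\]
has probability at least $\frac14$ under $P_0$.

For a call that does not touch $i$, the box for $P_i$ gives the same answer
as the box for $P_0$ with probability at least $\frac14$. Indeed, {\tt step}
returns $y$ with at least this probability. A call to {\tt lift} is legal in
either box exactly when $x\le z$ and $x'=y$, and both boxes then return $y$.
So $E$ has probability at least $4^{-2m-1}$ under $P_i$. As the sampler is
perfect for $P_i$, \eqref{e:piy} gives
\[
  2^{-4m-2}\le\pi_i(y)<2^{1-\ell}.
\]
Thus $m>(\ell-3)/4$, which is a contradiction. \qed

\begin{remark}
The chains in this family are even realizably monotone, because all the rows
of any one of them are carried by a single linearly ordered set. With a
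realization in hand, coupling from the past would sample each of them in
$O(1)$ expected steps. Thus Theorems~\ref{t:mono} and~\ref{t:lower} identify
the worst-case cost of having only upward kernels: the sampler must be told a
bound $s$, and must spend time proportional to it.
\end{remark}

\section{Spin systems}\label{s:spin}

Let $V$ be a set of $n\ge2$ sites and write $[q]=\{1,\dots,q\}$. Let $\pi$ be
a probability measure on $[q]^V$ with support $S$, and suppose that one
configuration $x_0\in S$ is known. The {\em Glauber dynamics\/} picks a site
$v$ uniformly and redraws its spin from the conditional law
$\pi_v(\cdot\,|\,x)$ given the other spins. In running times, an arithmetic
operation or the draw of a uniform random integer has unit cost.

The principal application in this section is the following.

\begin{theorem}\label{t:color}
Let $\pi$ be uniform on the proper $q$-colorings of a graph with $n$ vertices
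and maximum degree at most $\Delta$.
\begin{enumerate}
\item[\rm(a)] If $q\ge2\Delta+1$ and $\kappa=(q-2\Delta)/(q-\Delta)$, then
$\pi$ can be sampled perfectly in expected time
\[
  O\bigl(\kappa^{-2}q^2\log q\cdot n\log(nq)\bigr),
\]
where the implied constant is absolute.
\item[\rm(b)] For fixed $\Delta\ge3$ and $q>11\Delta/6$, $\pi$ can be sampled
perfectly in expected time $O(n\log n)$.
\end{enumerate}
\end{theorem}

Section~\ref{s:ls} obtains a burn-in from a logarithmic Sobolev inequality.
Sections~\ref{s:dob} and~\ref{s:local} construct couplers under two general
hypotheses, and Section~\ref{s:color} specializes to colorings.

\subsection{Burn-in from a logarithmic Sobolev inequality}\label{s:ls}

Write $\Ent_\pi(g)=\pi(g\log g)-\pi(g)\log\pi(g)$, and let $\Var_v$ and
$\Ent_v$ denote variance and entropy under $\pi_v(\cdot\,|\,x)$. We say that
$\pi$ satisfies ${\rm LS}(\alpha)$ if
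\[
  \alpha\Ent_\pi(f^2)\le\frac1n\sum_{v\in V}\pi(\Var_vf)
  \quad\text{for every $f:S\to\mathbb R$.}
\]
The right side is the Dirichlet form of the Glauber dynamics. Put
$\pi_*=\min_{x\in S}\pi(x)$.

\begin{lemma}\label{l:burn}
Suppose that $\pi$ satisfies ${\rm LS}(\alpha)$ with $\alpha>0$. Let $P$ be
the Glauber dynamics, and let $s=2t$ for an integer
\[
  t\ge\alpha^{-1}\bigl(1+\tfrac14\log\log(e/\pi_*)\bigr).
\]
Then $M=P^s$ and $\rho=P^s(x_0,\cdot)$ form a $\frac12$-burn-in.
\end{lemma}

\begin{proof}
Let $H_t=e^{-t(I-P)}$. By Diaconis and Saloff-Coste~\cite[Lemma~3.1 and
Theorem~3.7]{DSC}, the spectral gap $\lambda$ is at least $2\alpha$, and
\[
  \|H_t(x,\cdot)/\pi-1\|_{L^2(\pi)}\le e^{1-c}
  \quad\text{for }t\ge\frac{\log\log(1/\pi(x))}{4\alpha}+\frac c\lambda
\]
whenever $\pi(x)\le1/e$ and $c>0$. We take $c=2$. If $\pi(x)>1/e$, the same
norm is at most $e^{-\lambda t}\pi(x)^{-1/2}\le e^{-1}$. The matrix $P$ is an
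average of orthogonal projections in $L^2(\pi)$, so each of its eigenvalues
$\theta$ lies in $[0,1]$ and satisfies $\theta^t\le e^{-t(1-\theta)}$. The
spectral expansion now gives $\|P^t(x,\cdot)/\pi-1\|_{L^2(\pi)}\le e^{-1}$
for every $x$. By reversibility and the Cauchy--Schwarz inequality,
$|P^{2t}(x,y)/\pi(y)-1|\le e^{-2}<\frac13$, and~\eqref{e:burn} follows.
\end{proof}

\subsection{Dobrushin's condition}\label{s:dob}

Suppose that $\pi_v(\cdot\,|\,x)$ has been defined for every $x\in[q]^V$, not
only for $x\in S$, and does not depend on $x_v$. Let
\[
  c_{vu}:=\max\bigl\{\tv{\pi_v(\cdot\,|\,x)-\pi_v(\cdot\,|\,x')}:
  \text{$x$ and $x'$ differ only at $u$}\bigr\}.
\]
Changing one spin at a time, we get
\begin{equation}\label{e:infl}
  \tv{\pi_v(\cdot\,|\,x)-\pi_v(\cdot\,|\,z)}
  \le\sum_uc_{vu}{\bf 1}\{x_u\ne z_u\}.
\end{equation}
We make two assumptions, with $0<\kappa\le1$ and $0<\gamma\le1/e$.
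\begin{enumerate}
\item[(D1)] The matrix $C=(c_{vu})$ has operator norm at most $1-\kappa$ on
$\ell^2(V)$. This holds, for instance, if its row and column sums are at most
$1-\kappa$.
\item[(D2)] If $X$ has law $\pi$, then $\Prob(X_v=x_v\mid X_U=x_U)\ge\gamma$
for all $x\in S$, $U\subset V$, and $v\notin U$.
\end{enumerate}

\begin{theorem}\label{t:dob}
Assume {\rm(D1)} and {\rm(D2)}, and put $\Lambda=\log(1/\gamma)$. Then $\pi$
can be sampled perfectly with
$O\bigl(\kappa^{-2}\gamma^{-1}\Lambda\,n\log(n\Lambda)\bigr)$ expected
single-site updates. Each update evaluates at most two of the laws
$\pi_v(\cdot\,|\,x)$ and performs $O(q)$ further operations.
\end{theorem}

The next lemma follows the method of Marton~\cite{Marton}. We include a proof
because we must allow $S\ne[q]^V$.

\begin{lemma}\label{l:marton}
Under {\rm(D1)} and {\rm(D2)}, $\pi$ satisfies ${\rm LS}(\alpha)$ with
$\alpha=\gamma\kappa^2/\bigl(n(2+\Lambda)\bigr)$.
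\end{lemma}

\begin{proof}
Let $D$ denote relative entropy. For a probability measure $\nu$ on $S$,
write $\nu^v$ for its marginal at $v$, and put
\[
  D_v:=\Ex_\nu D\bigl(\nu_v(\cdot\,|\,X)\,\|\,\pi_v(\cdot\,|\,X)\bigr),\qquad
  \eps_v:=\Ex_\nu\tv{\nu_v(\cdot\,|\,X)-\pi_v(\cdot\,|\,X)}.
\]
By the inequalities of Pinsker and Jensen, $\eps_v^2\le D_v/2$. Let
$A=1/(\gamma\kappa^2)$.

We first bound the marginals. Given a coupling $(X,Z)$ of $\nu$ and $\pi$,
pick $v$ uniformly and redraw $(X_v,Z_v)$ from a maximal coupling of
$\nu_v(\cdot\,|\,X)$ and $\pi_v(\cdot\,|\,Z)$. This is an affine map of the
compact convex set of couplings into itself, so it has a fixed point. At the
fixed point, $\delta_v:=\Prob(X_v\ne Z_v)$ satisfies
\[
  \delta_v=\Ex\tv{\nu_v(\cdot\,|\,X)-\pi_v(\cdot\,|\,Z)}
  \le\eps_v+\sum_uc_{vu}\delta_u
\]
by~\eqref{e:infl}. Hence $\|\delta\|_2\le\|\eps\|_2/\kappa$ by~(D1). Bounding
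relative entropy by the chi-square distance and using~(D2), we have
\[
  D(\nu^v\|\pi^v)\le\frac1\gamma\sum_{c\in[q]}\bigl(\nu^v(c)-\pi^v(c)\bigr)^2
  \le\frac2\gamma\tv{\nu^v-\pi^v}^2\le\frac2\gamma\,\delta_v^2.
\]
Summing over $v$ gives
\begin{equation}\label{e:marg}
  \sum_vD(\nu^v\|\pi^v)\le A\sum_vD_v.
\end{equation}

Next we show by induction on the number of sites that
\begin{equation}\label{e:tensor}
  D(\nu\|\pi)\le A\sum_vD_v.
\end{equation}
For one site this is clear, since $A\ge1$. Conditioning $\pi$ on a possible
value of the spin at $v$ preserves (D1) and~(D2). So the chain rule and the
induction hypothesis give
$D(\nu\|\pi)\le D(\nu^v\|\pi^v)+A\sum_{u\ne v}D_u$. Averaging over $v$ and
using~\eqref{e:marg} proves~\eqref{e:tensor}.

For $\nu$ proportional to $f^2\pi$, inequality~\eqref{e:tensor} reads
$\Ent_\pi(f^2)\le A\sum_v\pi(\Ent_vf^2)$. Finally, for a probability measure
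whose smallest positive mass is $m\le\frac12$, Theorem~A.1 of~\cite{DSC}
gives
\[
  \Ent(f^2)\le\frac{\log(1/m-1)}{1-2m}\Var f\le\bigl(2+\log(1/m)\bigr)\Var f,
\]
where the fraction is read as $2$ at $m=\frac12$. By~(D2), it follows that
$\Ent_vf^2\le(2+\Lambda)\Var_vf$, and the lemma is proved.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{t:dob}.]
By~(D2), $\pi_*\ge\gamma^n$. Lemmas~\ref{l:burn} and~\ref{l:marton} therefore
give~\eqref{e:burn} for the Glauber dynamics, with $s$ of the order stated in
the theorem.

We use the standard one-step maximal coupling, analyzed as in~\cite{Hayes}.
Let the leader record the sites it updates and the spins it assigns. If the
leader, in state $Y$, assigns $c$ to $v$, then the follower, in state $Z$,
also updates $v$. It takes the spin $c$ with probability
$\min\{1,\pi_v(c\,|\,Z)/\pi_v(c\,|\,Y)\}$. Otherwise it draws a spin from the
normalized positive part of $\pi_v(\cdot\,|\,Z)-\pi_v(\cdot\,|\,Y)$. Averaged
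over the leader, the follower is a Glauber chain, so this is a coupler.

Let $\delta_t(v)$ be the probability that the two chains disagree at $v$ at
time $t$. By~\eqref{e:infl},
$\delta_{t+1}\le\bigl((1-\frac1n)I+\frac1nC\bigr)\delta_t$ entrywise. Hence
\[
  \Prob(Z_t\ne Y_t)\le\sqrt n\,\|\delta_t\|_2\le n(1-\kappa/n)^t.
\]
So $p\ge\frac12$ for $\tau=\lceil(n/\kappa)\log(2n)\rceil$, and
Theorem~\ref{t:general} applies.
\end{proof}

\subsection{Local path couplings}\label{s:local}

A proof by path coupling~\cite{BD} specifies a coupling only for
configurations that differ at one site. We now show that, for local chains,
this is enough to simulate a follower in constant time per step.

Let $V$ be the vertex set of a graph of maximum degree at most $\Delta$. Let
$B(v,r)$ be the ball of radius $r$ about $v$, and let $d$ be Hamming distance
on $[q]^V$. Fix $r$ and a finite set $\Xi$ of labels. An {\em instruction\/}
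is a pair $e=(v,\xi)\in V\times\Xi$, and it is said to be {\em based\/} at
$v$.

\begin{definition}\label{d:local}
A {\em local rule\/} for $\pi$ is a family of maps $f_e:[q]^V\to[q]^V$ such
that $f_{(v,\xi)}$ reads and changes only the spins in $B(v,r)$, each $f_e$
maps $S$ into $S$, and applying a uniformly random instruction preserves
$\pi$. The rule is {\em $\kappa$-contractive\/} if, whenever $x,x'\in[q]^V$
differ only at a site $u$, there is a coupling $(e,e')$ of two uniform
instructions such that $e=e'$ unless both are based in $B(u,r)$, and
\begin{equation}\label{e:contract}
  \Ex\,d(f_ex,f_{e'}x')\le1-\kappa/n.
\end{equation}
\end{definition}

\begin{theorem}\label{t:local}
Fix $q$, $\Delta$, $r$, $\Xi$, and positive constants $\kappa$, $c$,
$\gamma$. Suppose that $\pi$ has a $\kappa$-contractive local rule, satisfies
${\rm LS}(c/n)$, and has $\pi_*\ge\gamma^n$. Suppose also that an instruction
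or a Glauber update can be carried out in time $O(1)$. Then $\pi$ can be
sampled perfectly in expected time $O(n\log n)$.
\end{theorem}

\begin{proof}
Lemma~\ref{l:burn} provides a $\frac12$-burn-in costing $O(n\log n)$. It
remains to construct a coupler.

Let $x$ and $x'$ differ only at $u$. A coupling as in
Definition~\ref{d:local} is given by a doubly stochastic matrix on
$B(u,r)\times\Xi$. By Birkhoff's theorem, the left side of~\eqref{e:contract}
is minimized by a permutation. Extend a minimizing permutation by the
identity to a permutation $\theta_{x,x'}$ of $V\times\Xi$. The minimization
involves only the spins in $B(u,2r)$. So, with a fixed rule for breaking
ties, $\theta_{x,x'}$ can be evaluated in time $O(1)$.

Greedily partition $V$ into $O(1)$ classes, so that distinct sites in one
class are at distance greater than $2r$. Order the sites class by class.

The leader is a sequence of $\tau$ independent uniform instructions, applied
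starting from $x_0$. Suppose that the leader is in state $Y$ and is about to
use $e$, and that the follower is in state $Z$. Let $u_1<\dots<u_k$ be the
sites at which $Y$ and $Z$ differ. Let $x^j$ agree with $Z$ at
$u_1,\dots,u_j$ and with $Y$ elsewhere. Put
\[
  e^0:=e,\qquad e^j:=\theta_{x^{j-1},x^j}(e^{j-1})\quad(1\le j\le k).
\]
The follower uses the instruction $e^k$. Given the past of both chains, each
$e^j$ is the image of $e$ under a fixed permutation, and so is uniform.
Averaged over the leader, the follower therefore moves by independent uniform
instructions, and we have a coupler. By~\eqref{e:contract} and the triangle
inequality,
\[
  \Ex\,d(f_eY,f_{e^k}Z)\le\sum_{j=1}^k\Ex\,d(f_{e^{j-1}}x^{j-1},f_{e^j}x^j)
  \le(1-\kappa/n)\,d(Y,Z).
\]
Hence $p\ge\frac12$ for $\tau=\lceil(n/\kappa)\log(2n)\rceil$.

Finally, we compute $e^k$ one class at a time. The $j$th permutation moves
only instructions based in $B(u_j,r)$, and keeps them based there. These
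balls are disjoint for sites in one class. So at most one permutation from
each class can move the current instruction, and we find it by inspecting the
ball of radius $r$ about the base of that instruction. The spins needed to
evaluate it are read directly from $Y$ and $Z$, since $x^j$ agrees with $Z$
at all sites $\le u_j$ and with $Y$ at all later sites. Thus a step of the
follower takes time $O(1)$, for every leader. Now apply
Theorem~\ref{t:general}.
\end{proof}

\subsection{The proof of Theorem~\ref{t:color}}\label{s:color}

In both parts, a proper coloring $x_0$ is found greedily.

\begin{proof}[\bf Proof of (a).]
For any $x\in[q]^V$, let $\pi_v(\cdot\,|\,x)$ be uniform on the colors not
used by the neighbors of $v$. There are at least $q-\Delta$ such colors, and
recoloring one neighbor adds at most one and removes at most one. So
$c_{vu}\le1/(q-\Delta)$ if $u$ and $v$ are adjacent, and $c_{vu}=0$
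otherwise. This gives~(D1) with the stated $\kappa$.

For~(D2), let $x$ be proper, let $v\notin U$, and condition on $X_U=x_U$. No
neighbor of $v$ in $U$ has the color $x_v$. Each other neighbor has that color
with probability at most $1/(q-\Delta)\le1/(\Delta+1)$, given any colors of
the remaining vertices. So with probability at least
$(1-1/(\Delta+1))^\Delta\ge1/e$, no neighbor has the color $x_v$. Given this,
$X_v=x_v$ with probability at least $1/q$. Thus~(D2) holds with
$\gamma=1/(eq)$. Each update takes time $O(q)$, and Theorem~\ref{t:dob}
gives the result.
\end{proof}

For part~(b) we use two published results. The first concerns Vigoda's
{\em flip dynamics\/} on $[q]^V$. A step picks a vertex $v$ and a color $c$
uniformly. It finds the {\em cluster\/} of vertices reachable from $v$ along
paths whose colors alternate between $x_v$ and $c$. If the cluster has size
$j\le6$, its two colors are interchanged with probability $p_j/j$, where
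\[
  (p_1,\dots,p_6)=\bigl(1,\tfrac{13}{42},\tfrac16,\tfrac2{21},\tfrac1{21},
  \tfrac1{84}\bigr).
\]
Otherwise the chain stays put. The dynamics keeps proper colorings proper and
preserves $\pi$. Fix $\Delta\ge3$ and $q>11\Delta/6$.
\begin{enumerate}
\item[(F1)] (Vigoda~\cite{Vigoda}.) If $x,x'\in[q]^V$ differ only at $u$,
there is a coupling of one step from $x$ and from $x'$ after which the
expected Hamming distance is at most $1-(q-11\Delta/6)/(nq)$. In it the two
copies make the same move, unless each of them either stays put or flips a
cluster meeting $B(u,1)$.
\item[(F2)] (Blanca, Caputo, Chen, Parisi, \v Stefankovi\v c, and
Vigoda~\cite{BCCPSV}.) There is a constant $c=c(q,\Delta)>0$ such that $\pi$
satisfies ${\rm LS}(c/n)$ on every graph of maximum degree at most $\Delta$.
\end{enumerate}

\begin{proof}[\bf Proof of (b).]
The $p_j$ are rational, so the flip dynamics is a local rule with $r=7$ and a
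finite label set. Double the label set, letting the new labels do nothing. We
check that this lazy rule is $\kappa$-contractive with
$\kappa=(q-11\Delta/6)/(2q)$.

Let $x$ and $x'$ differ only at $u$. Let $\Gamma$ be the joint law of two
moves which, with probability $\frac12$ each, are coupled as in~(F1) or are
both null. Then $\Gamma$ couples the two lazy steps, and the expected distance
after it is at most $1-\kappa/n$.

Call an instruction {\em near\/} if it is based in $B(u,7)$, and {\em far\/}
otherwise. A far instruction makes the same move from $x$ as from $x'$. For a
move $m$, let $\varphi(m)$ be the probability that a uniform instruction is
far and makes $m$. We claim that $\Gamma(m,m)\ge\varphi(m)$.

If $m$ is a flip made by a far instruction, then its cluster misses $B(u,1)$,
and the claim follows from~(F1). Now let $m$ be the null move, and put
$\zeta=|B(u,7)|/(2n)$. The first copy stays put with probability at least
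$\varphi(m)+\zeta$, because of the new labels at near sites. When it stays
put, the second copy moves only by flipping a cluster that meets $B(u,1)$.
That requires a near instruction with an old label, and so has probability at
most $\zeta$. The claim follows.

Subtract $\varphi$ from the diagonal of $\Gamma$. What remains is a coupling
of the moves made by near instructions from $x$ and from $x'$. Choose the two
near instructions conditionally on their moves, and pair each far instruction
with itself. This is a coupling of the kind required in
Definition~\ref{d:local}. Since $\pi_*\ge q^{-n}$, the result follows
from~(F2) and Theorem~\ref{t:local}.
\end{proof}

\begin{remark}
Approximate sampling is known for ratios $q/\Delta$ somewhat below $11/6$,
through path coupling in other metrics~\cite{CDMPP,CV}.
Theorem~\ref{t:general} is indifferent to the metric, but we have not worked
out a constant-time follower for those couplings. Our method says nothing
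about chains for which rapid mixing is known but no coupling can be
simulated.
\end{remark}

\end{document}
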